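\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Corona Theorem and the Ising Energy Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the corona theorem for plane domains whose Carath\'eodory metric, which is the energy metric of the critical Ising model, is comparable to the quasihyperbolic metric, provided that the domain is Gromov hyperbolic or has injectivity radius bounded above. In particular, the corona theorem holds on every planar Galois covering of a compact Riemann surface. The proof rests on a monotone quantity on a tree of closed curves, whose increments control the oscillation of the corona data.
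\end{abstract}

\maketitle

\section{Introduction}

The fermion of the critical Ising model is a holomorphic function with a twisted reality condition on the boundary. Hongler and Phong \cite{HP} used this condition to put the $L^2$ theory of holomorphic functions on a smooth multiply-connected domain in the same form as on the disk. They also attached to the domain a conformally invariant metric, the energy density of the model. As explained in Section \ref{s:metric}, this is the Carath\'eodory metric, which measures the supply of \emph{bounded} holomorphic functions.

\smallskip
This paper concerns the $L^\infty$ theory, whose central question is the corona problem. We say that \emph{the corona theorem holds on $\Omega$} if, for every holomorphic $f:\Omega\to\C^n$ with $0<\delta\le|f|\le1$, there is a bounded holomorphic $g:\Omega\to\C^n$ with $f\cdot g=\sum f_jg_j=1$. We prove it for two large classes of domains on which the energy metric is, up to a constant, as large as possible.

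\smallskip
For the disk the theorem is due to Carleson \cite{C1}, and it extends to finitely connected domains \cite{Al}. The difficulty in infinite connectivity is to obtain bounds independent of the number of holes. Positive results are known for the domains of Behrens \cite{Be}, for complements of subsets of the line \cite{C2,GJ} and of certain smooth curves \cite{Mo,EG}, and for complements of homogeneous subsets of Lipschitz graphs \cite{ND}. Jones and Marshall \cite{JM} treated domains where the critical points of Green's function form an interpolating sequence. Their criterion fails for square Cantor sets whose gaps have a fixed proportion, by an observation of Jones reported in \cite{Ha}. Handy \cite{Ha}, in the work closest to ours, handled square Cantor sets whose $n$th gaps have proportion $o(1/\log\log n)$. On Riemann surfaces the theorem can fail, as shown by Cole (see \cite{BD}), even on coverings of compact surfaces \cite{La}.

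\smallskip
In our domains there may be topology at every scale and near every boundary point. We pass to the dual problem and run a stopping time argument on a tree of closed curves, adapted to the dual function. The duality and a final integration by parts come from Wolff's proof on the disk (see \cite{Ga}), and martingales were used for the corona problem by Varopoulos \cite{Va}. A rigidity lemma handles the curves near which the dual function varies moderately. The remaining curves are absorbed by Green's formula, with a slightly convexified weight of the kind used in Carleman estimates \cite{KT}.

\smallskip
We do not treat arbitrary plane domains. The lower bound on the metric is essential to our proof, and our theorem does not contain that of Garnett and Jones \cite{GJ}, which needs no such bound.

\section{Statement of the main results}

Let $\Omega\subsetneq\C$ be a domain and let $d(z)$ be the distance from $z$ to $\partial\Omega$. The quasihyperbolic metric is $|dz|/d(z)$. The Carath\'eodory metric has density
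\[
c_\Omega(z)=\sup\{|F'(z)|:\ F\text{ holomorphic on }\Omega,\ |F|\le1\}\le 1/d(z).
\]

\begin{thm}\label{main}
Assume that $\inf_\Omega c_\Omega d>0$ and that one of the following holds.

{\rm(a)} The quasihyperbolic metric of $\Omega$ is Gromov hyperbolic.

{\rm(b)} Every point of $\Omega$ lies on a non-contractible loop of uniformly bounded quasihyperbolic length.

\noindent Then the corona theorem holds on $\Omega$.
\end{thm}

Condition (a) holds for all uniform and inner uniform domains. Condition (b) puts no restriction on the large-scale geometry. In the presence of symmetry, no hypothesis is needed at all.

\begin{cor}\label{cover}
The corona theorem holds on every plane domain which is a Galois covering of a compact Riemann surface.
\end{cor}

Theorem \ref{main} follows from a Euclidean statement, which we prove first. Let $K\subset\C$ be a compact set of diameter $1$ such that $\Omega=\widehat\C\setminus K$ is connected, and let $d=\dist(\cdot,K)$. We write $B(z,r)$ for Euclidean disks and $\B(z,t)$ for balls of the metric $|dz|/d$.

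Fix $M\ge3$. A \emph{cluster} $Q$ of size $r_Q=r\in\{1,4^{-1},4^{-2},\dots\}$ is the polynomial hull of a component of $\{d\le r\}$ of diameter at most $Mr$. Its boundary is connected, and $d=r$ on it. We fix a point $z_Q\in\partial Q$ and put $Q[t]=\{\dist(\cdot,Q)<tr_Q\}$. There is a unique cluster $Q_0$ of size $1$, and it contains all the others. Our two hypotheses are as follows, with $\gamma$ denoting analytic capacity.

\smallskip
(T) There is $\kappa>0$ with $\gamma(K\cap\overline B(x,s))\ge\kappa s$ for $x\in K$ and $0<s\le1$.

\smallskip
(S) There are $M$, $L$, $C$ and smooth functions $\psi,\eta$ on $\Omega\cap\C$ with
\[
C^{-1}d\le\psi\le Cd,\qquad |\eta|\le Cd,\qquad |\nabla\psi|+d|\Delta\psi|+|\nabla\eta|\le C,
\]
such that $\Delta\psi\le0$ and $\partial\eta=1$ on $Q_0\cap\Omega$ outside $\mathcal B=\bigcup_Q\B(z_Q,L)$.

\smallskip
Thus, away from the clusters, $\psi$ and $\eta$ behave like $y$ and $2iy$ on a half-plane.

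\begin{thm}\label{euclid}
Under {\rm(T)} and {\rm(S)} the corona theorem holds on $\Omega$. The bound on $g$ depends only on $n$, $\delta$ and the constants in {\rm(T)} and {\rm(S)}.
\end{thm}

For example, let $K$ be a square Cantor set whose contraction ratios stay in a compact subset of $(\frac14,\frac12)$, such as the square of the middle-thirds set. Its pieces carry measures with growth exponent greater than $1$, which gives (T). For $M$ and $L$ large, $\mathcal B$ covers $Q_0\cap\Omega$, which gives (S).

\section{Proof of Theorem \ref{euclid}}\label{s:proof}

Constants $C,c>0$ depend only on the data named in the theorem. We may assume that $f$ is not constant. After increasing $L$, we may also assume that $\B(z_Q,L)$ contains the $0.9r_Q$-neighborhood of $\partial Q$.

Two distinct clusters are either disjoint, or one lies in the interior of the other. If $Q'\subset Q$, then $Q'[1/2]\subset Q[1/2]$. This is clear if $r_{Q'}\le r_Q$, and otherwise the connected set $Q'[1/2]$ misses $\partial Q$. Clusters of size $r$ contain pairwise disjoint disks of radius $r$. Hence, for each $t$, the balls $\B(z_Q,t)$ have bounded overlap.

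By chaining small disks, one obtains the following Harnack and Poincar\'e inequalities on concentric balls $\B_t\subset\B_{t'}$, with constants depending on $t<t'$:
\begin{gather}
\fint_{\B_t}|v|+\int_{\B_t}\Delta v\le C\inf_{\B_t}|v|\qquad\text{if $v\le0$ is subharmonic on $\B_{t'}$},\label{harnack}\\
\inf_{a\in\mathbb R}\Big(\fint_{\B_t}|v-a|^4\Big)^{1/4}\le C\|\nabla v\|_{L^2(\B_{t'})}.\label{poincare}
\end{gather}

\subsection{The dual problem}
Fix a small $\e>0$ and let $X=\{d\ge\e\}\cup\{\infty\}$. Choose a holomorphic $g^0$ on $\Omega$, possibly unbounded, with $f\cdot g^0=1$. If $U$ is a square matrix holomorphic near $X$, then $g^0+(U-U^T)f$ is another solution. By the Hahn--Banach theorem, the maximum principle and Montel's theorem, it suffices to prove
\begin{equation}\label{goal}
\Big|\int g^0\cdot d\nu\Big|\le C,
\end{equation}
with $C$ independent of $\e$. Here $\nu$ is any $\C^n$-valued measure of total variation $1$ on $\partial X$ such that the matrix measure $\mu=f\nu^T-\nu f^T$ annihilates all functions holomorphic near $X$.

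Let $h(z)=\mathcal C\mu(z)=\frac1\pi\int\frac{d\mu(x)}{z-x}$. Then $\db h=\mu$, $h=0$ on $\{d<\e\}$, and $|h|\le Cd^{-2}$ for $d\ge1$. Products with $h$ are extended by zero across $K$. If $a\in K$ is a point nearest to $z$, the annihilation property gives
\[
h(z)=\frac1\pi\int\frac{(z-a)^2}{(x-a)^2}\,\frac{d\mu(x)}{z-x}.
\]
For $d(z)\le t\e$ the first factor has modulus at most $C_t\e^2/(\e+|z-x|)^2$. Therefore
\begin{equation}\label{bottom}
\int_{\{d\le t\e\}}|h|\le C_t\,\e.
\end{equation}

Put $\tilde h=h^Tg^0$, so that $\db\tilde h=\nu-(g^0\cdot\nu)f$. The matrix $h-(f\tilde h^T-\tilde hf^T)$ is entire and vanishes near $K$, so it is zero. Consequently, if $f\cdot G=f\cdot G'=1$ and $f\cdot Y=0$, then
\begin{equation}\label{koszul}
\tilde h\cdot Y=G^ThY,\qquad \tilde h\cdot(G'-G)=G^ThG'.
\end{equation}
For any smooth $G$ on $\Omega$ with $f\cdot G=1$ we have
\[
\int g^0\cdot d\nu=\int G\cdot d\nu+\int\tilde h\cdot\db G.
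\]
We shall construct such a $G$, depending on $\nu$, with $|G|\le C$ and $|\int\tilde h\cdot\db G|\le C$.

\subsection{A monotone quantity}
Let $L_1=3L+3$ and $W_Q=\B(z_Q,L_1)$. From now on we keep only the clusters with $r_Q\ge C_0\e$, where $C_0$ is so large that $d>5\e$ on $\B(z_Q,L_1+2)$. They form a finite tree with root $Q_0$. Set
\[
\phi_Q=r_Q\sup_{W_Q}|h|,\qquad \rho_Q=\sup_{W_Q}|f-f(z_Q)|.
\]
Let $\varphi_Q$ be a smooth cutoff, equal to $1$ on $Q$, supported in $Q[1/10]$, with $|\nabla\varphi_Q|\le C/r_Q$.

For $v\in\C^n$, let $k(v)$ be the vector of all monomials in $v$ of degree at most $n+2$, including $1$. Call a matrix function $\uu$ \emph{admissible} for $Q$ if it is holomorphic on $\Omega\cap Q[1/2]$ and $|\uu|\le1$. We use the Hilbert--Schmidt norm and the pairing $\uu\cdot\mu=\sum u_{ij}\mu_{ij}$. Define
\[
N(Q)=\sup_{\uu}\Big|\int_Qk(f)\,\uu\cdot d\mu\Big|.
\]
The supremum is attained at some $\uu_Q$, and we write the corresponding integral as $N(Q)e_Q$ with $|e_Q|=1$. Since
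\begin{equation}\label{flux}
\int_Qk(f)\,\uu\cdot d\mu=-\int k(f)\,(\uu\cdot h)\,\db\varphi_Q,
\end{equation}
we have $N(Q)\le C\phi_Q$. Let $\mathcal S=\{v:\delta\le|v|\le1\}$, and let $V_Q\in\mathcal S$ minimize $\dist(e_Q,\C k(V))$ over $V\in\mathcal S$.

Put $\sigma=|k(f)||\mu|$. If $Q_1,\dots,Q_m$ are the children of $Q$, then
\[
D(Q):=\sum_iN(Q_i)+\sigma\Big(Q\setminus\bigcup_iQ_i\Big)-N(Q)\ge0,
\]
because admissibility passes to subclusters. For any family $\mathcal F$ of disjoint clusters in a cluster $T$, telescoping gives
\begin{equation}\label{tele}
\sum_{Q\in\mathcal F}N(Q)+\sigma\Big(T\setminus\bigcup\mathcal F\Big)-N(T)=\sum_{Q'}D(Q'),
\end{equation}
where $Q'$ runs over the clusters in $T$ contained in no member of $\mathcal F$. For $Q\subset T$ we also define
\[
D^*(Q)=\sum_{Q'\subset Q}\Big(\frac{r_{Q'}}{r_Q}\Big)^{1/4}D(Q'),\qquad
D(T,Q)=N(Q)-\re\Big\langle\int_Qk(f)\,\uu_T\cdot d\mu,\ e_T\Big\rangle.
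\]

\begin{lem}[Comparison]\label{comparison}
{\rm(a)} We have $\sum_QD(Q)\le C$ and $\sum_QD^*(Q)\le C$.

{\rm(b)} We have $D(T,Q)\ge0$, and $\sum_{Q\in\mathcal F}D(T,Q)$ is at most the right side of \eqref{tele}.

{\rm(c)} If $Q\subset T$ and $N(Q)>0$, then
\[
|f(z_Q)-V_T|\le C\,\frac{\phi_Q\rho_Q}{N(Q)}+C\Big(\frac{D(T,Q)}{N(Q)}\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
The first bound in (a) is \eqref{tele} with $T=Q_0$ and $\mathcal F$ empty. The second follows because a cluster $Q'$ has boundedly many ancestors of each size, and none of size less than $r_{Q'}/M$. For (b), split the integral defining $N(T)e_T$ over $\mathcal F$ and its complement.

For (c), let $m=\int_Qk(f)\,\uu_T\cdot d\mu$. Since $|m|\le N(Q)$, we have $|m-N(Q)e_T|^2\le2N(Q)D(T,Q)$. By \eqref{flux}, $m$ is within $C\phi_Q\rho_Q$ of the line $\C k(f(z_Q))$. So the distance from $e_T$ to this line is bounded by the right side of (c), and by minimality so is its distance to $\C k(V_T)$. The angle between these two lines is at least $c|f(z_Q)-V_T|$.
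\end{proof}

The next lemma is the only place where (T) is used. It is proved in Section \ref{s:key}.

\begin{lem}[Key Lemma]\label{key}
There is a constant $C_1$ with the following property. Suppose that $\lambda\ge1$, $\phi_Q>0$ and
\begin{equation}\label{freq}
\fint_{W_Q}\log|h|\ge\log\sup_{W_Q}|h|-\lambda.
\end{equation}
Then:

{\rm(a)} $N(Q)\ge e^{-C_1\lambda}\phi_Q$.

{\rm(b)} If also $\rho_Q\ge e^{-\lambda}$, then $D^*(Q)\ge e^{-C_1\lambda}\phi_Q$.
\end{lem}

\subsection{The stopping time}
Fix an integer $p\ge\max(3,2C_1)$ and let
\[
\Psi(b)=2pb-\sqrt{-b},\qquad b\le-1.
\]
Then $0<\Psi'\le2p+1$ and $\Psi''(b)=\frac14(-b)^{-3/2}$. For a cluster $R$, define on $\{d>\e\}$
\[
\alpha=\log|h|,\qquad \beta=\log\frac{|f-V_R|}6,\qquad w_R=e^{\alpha+\Psi(\beta)}.
\]
The function $\log w_R$ is subharmonic, and $w_R\le|h|\,|f-V_R|^{2p}$.

We select certain clusters, called \emph{tops}. The root is a top. The \emph{exits} of a top $R$ are the maximal clusters $Q\subsetneq R$ satisfying
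\begin{equation}\label{test}
0<\sup_{\B(z_Q,L_1+1)}w_R\le\Lambda\sup_{\B(z_Q,L)}w_R,
\end{equation}
and they are tops too. The constant $\Lambda$ is fixed in the proof of Lemma \ref{zone}. For an exit $Q$ of $R$ put $\theta_Q=\sup_{W_Q}|f-V_R|$, and put $\theta_{Q_0}=1$.

\begin{lem}[Exits]\label{exits}
For every top $Q\ne Q_0$,
\begin{equation}\label{exit}
\phi_Q\le C\theta_Q^{-1/2}N(Q),\qquad \sup_{W_Q}|f-V_Q|\le C\theta_Q^{1/2}.
\end{equation}
Moreover $\sum\phi_Q\theta_Q^p\le C$, where the sum is over all tops.
\end{lem}

\begin{proof}
Let $Q$ be an exit of $R$. Write $\theta=\theta_Q$, $K_\theta=\log(6/\theta)\ge1$ and $u=\log w_R$. By \eqref{test} and \eqref{harnack}, on $\B(z_Q,L_1+\frac34)$ the function $u$ has bounded mean oscillation and bounded Riesz mass. Now
\[
\Delta u\ge\Psi''(\beta)|\nabla\beta|^2=4\,|\nabla(-\beta)^{1/4}|^2.
\]
By \eqref{poincare} there is $t\ge1$ with $\fint|(-\beta)^{1/4}-t|^4\le C$ on $\B(z_Q,L_1+\frac12)$. Hence $\fint|\beta+t^4|\le Ct^3$ there. Since $\beta$ is subharmonic, $-K_\theta=\sup_{W_Q}\beta\le-t^4+Ct^3$, and so $t\le CK_\theta^{1/4}$. As $\Psi$ is Lipschitz, $\alpha=u-\Psi(\beta)$ has mean oscillation at most $CK_\theta^{3/4}$ on the same ball. Since $\alpha$ is subharmonic, \eqref{freq} holds with $\lambda=CK_\theta^{3/4}$.

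This $\lambda$ is sublinear in $K_\theta$, so Lemma \ref{key}(a) gives the first inequality in \eqref{exit}. The second follows from Lemma \ref{comparison}(c) with $T=Q$, because $D(Q,Q)=0$ and $\rho_Q\le2\theta$. With $T=R$ we obtain instead
\[
\theta\le\rho_Q+|f(z_Q)-V_R|\le C\theta^{-1/2}\rho_Q+C\big(\theta^{-1/2}D(R,Q)/\phi_Q\big)^{1/2}.
\]
Thus either $D(R,Q)\ge c\phi_Q\theta^{5/2}$ or $\rho_Q\ge c\theta^{3/2}$. In the second case Lemma \ref{key}(b) applies with $\lambda=2K_\theta+C$ and gives $D^*(Q)\ge c\phi_Q\theta^{2C_1}$. In both cases
\[
\phi_Q\theta^p\le C\big(D^*(Q)+D(R,Q)\big).
\]
Now sum, using Lemma \ref{comparison}(a) and (b). Each cluster occurs in \eqref{tele} for only one top $R$ with its family of exits. Finally, $\phi_{Q_0}\le C$.
\end{proof}

Let $Z_R$ be the part of $\Omega\cap R$ outside the exits of $R$, and let $Z_R^t$ be its quasihyperbolic $t$-neighborhood. Let $\mathcal W_R$ be the union of the balls $W_Q$, where $Q$ is $R$ or an exit of $R$. The boundary of $Z_R$ in $\Omega$ lies in the corresponding balls $\B(z_Q,L)$, so $Z_R^{2L+3}\setminus Z_R\subset\mathcal W_R$. In particular, the sets $Z_R^{2L+3}$ have bounded overlap. Put
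\[
E_R=\int_{\mathcal W_R}\frac{w_R}d+\frac1\e\int_{Z_R^{2L+3}\cap\{d\le C_2\e\}}|h|,
\]
where $C_2=e^LC_0$. By \eqref{exit}, the ball $W_Q$ contributes at most $C\phi_Q\theta_Q^p$ to the first integral, both when $Q$ is an exit and when $Q=R$. Lemma \ref{exits} and \eqref{bottom} therefore give
\begin{equation}\label{sumE}
\sum_RE_R\le C.
\end{equation}

\begin{lem}[Absorption]\label{zone}
If $\Lambda$ is large enough, then for every top $R$,
\[
\int_{Z_R^{2L+2}\cap\{d\ge4\e\}}\psi\,\Delta w_R+\int_{Z_R\cap\mathcal B}\frac{w_R}d\le CE_R.
\]
\end{lem}

\begin{proof}
We drop the index $R$. Constants in this proof do not depend on $\Lambda$. Choose a cutoff $0\le\chi\le1$, equal to $1$ on $Z^{2L+2}\cap\{d\ge4\e\}$, supported in $Z^{2L+3}\cap\{d\ge2\e\}$, with $|\nabla^j\chi|\le Cd^{-j}$ for $j=1,2$. By Green's formula and (S),
\begin{equation}\label{green}
I:=\int\chi\psi\,\Delta w=\int w\,\Delta(\chi\psi)\le CE+C\int_{Z\cap\mathcal B}\frac wd,
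\end{equation}
and $I$ is finite.

Consider a point of $Z\cap\mathcal B$ outside $\mathcal W$ with $d>C_2\e$. It lies in $\B(z_Q,L)$ for some cluster $Q$ of our tree, and its distance to the boundary of $Z$ is at least $L_1-L$. Hence $\B(z_Q,L_1-2L)\subset Z$. It follows that $Q\subsetneq R$ lies in no exit, so $Q$ fails \eqref{test}. It also follows that $\chi=1$ on $\B(z_Q,L_1+2)$.

Since $\sqrt w$ is subharmonic, $\Delta w\ge2|\nabla\sqrt w|^2$. The mean value inequality and \eqref{poincare} give
\[
\sup_{\B(z_Q,L_1+1)}w\le C\sup_{\B(z_Q,L)}w+C\int_{\B(z_Q,L_1+2)}\Delta w.
\]
As \eqref{test} fails, for large $\Lambda$ this yields
\[
\int_{\B(z_Q,L)}\frac wd\le\frac C\Lambda\int_{\B(z_Q,L_1+2)}\chi\psi\,\Delta w.
\]
By bounded overlap, $\int_{Z\cap\mathcal B}w/d\le CE+CI/\Lambda$. For large $\Lambda$ the last term can be absorbed in \eqref{green}.
\end{proof}

\subsection{Construction of $G$}
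For $V\in\mathcal S$, choose a smooth function $G_V$ near $\mathcal S$ with $v\cdot G_V(v)=1$, equal to $\bar V/(v\cdot\bar V)$ for $|v-V|\le\delta/3$ and to $\bar v/|v|^2$ for $|v-V|\ge\delta/2$. A convex combination with a cutoff does this, with derivatives bounded uniformly in $V$.

Put $U_{Q_0}=V_{Q_0}$. For an exit $Q$ of $R$, put $U_Q=U_R$ if $|V_Q-U_R|\le\delta/4$. Otherwise put $U_Q=V_Q$ and call $Q$ a \emph{transition}. Let $\zeta_R=\varphi_R-\sum_Q\varphi_Q$, the sum being over the exits of $R$. On $\Omega$, this function is supported in $Z_R^{2L+2}$ and equals the indicator of $Z_R$ outside $\mathcal W_R$. Set
\[
G=(1-\varphi_{Q_0})\,G_{U_{Q_0}}(f)+\sum_R\zeta_R\,G_{U_R}(f).
\]
Then $f\cdot G=1$ and $|G|\le C$. By \eqref{koszul}, $\int\tilde h\cdot\db G$ is a sum of three kinds of terms. We use throughout that $|f'|\le1/d$.

\smallskip
\emph{The outer term} comes from $(1-\varphi_{Q_0})\,\db G_{U_{Q_0}}(f)$. It is at most $C\int_{\{d\ge1\}}d^{-3}\le C$.

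\smallskip
\emph{The zone terms} have the form
\[
\int\zeta_R\sum_{i,j,l}h_{ij}\,\Xi_{ijl}(f)\,\overline{f_l'},
\]
where $\Xi$ has bounded derivatives and vanishes for $|v-V_R|\le\delta/12$. We suppress the indices. Let $\chi_0$ be a cutoff, equal to $0$ for $d\le4\e$ and to $1$ for $d\ge5\e$. The part with the factor $1-\chi_0$ is at most $CE_R$. In the rest, write $1=(1-\partial\eta)+\partial\eta$ and integrate by parts, to get
\[
\int(1-\partial\eta)\,\chi_0\zeta_R\,h\,\Xi(f)\overline{f'}-\int\eta\,\partial\big(\chi_0\zeta_R\,h\,\Xi(f)\big)\overline{f'}.
\]
Where $|f-V_R|\ge\delta/12$, we have $w_R\ge c|h|$ and $\Psi''(\beta)\ge c$. On that set, therefore,
\[
\Delta w_R\ge c|h|\big(|\nabla\alpha|^2+\Delta\alpha+|\nabla\beta|^2+\Delta\beta\big)\ge c\big(|h'|^2/|h|+|h||f'|^2\big).
\]
So the terms in which $\partial$ falls on $h\,\Xi(f)$ have integrand at most $C\psi\,\Delta w_R$. The other terms have integrand at most $Cw_R/d$, and are supported in $\mathcal W_R$, in $Z_R\cap\mathcal B$, or in $\{d\le5\e\}$. By Lemma \ref{zone} the zone term is at most $CE_R$, and \eqref{sumE} bounds the sum.

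\smallskip
\emph{The transition terms} are
\[
J_Q=\int G_{U_R}(f)^T\,h\,G_{V_Q}(f)\,\db\varphi_Q,
\]
where $Q$ is a transition and an exit of $R$. Fix a small constant $\theta_0$. If $\theta_Q\ge\theta_0$, then $|J_Q|\le C\phi_Q\le C\phi_Q\theta_Q^p$.

Suppose that $\theta_Q<\theta_0$. By \eqref{exit}, $|V_Q-V_R|\le C\theta_Q^{1/2}$, so both $G_{U_R}$ and $G_{V_Q}$ are holomorphic for $|v-V_R|\le\delta/20$. Replace their product by its Taylor polynomial of degree $p-1$ at $V_R$. Evaluated at $f$, this polynomial is a bounded multiple of an admissible function. By \eqref{flux},
\[
|J_Q|\le CN(Q)+C\phi_Q\theta_Q^p.
\]
Let $T$ be the smallest transition strictly containing $Q$, or the root if there is none. Then $U_R=V_T$, so $|f(z_Q)-V_T|\ge\delta/5$ by \eqref{exit}. In Lemma \ref{comparison}(c), the first term on the right is at most $C\theta_Q^{1/2}$. For small $\theta_0$ it follows that $N(Q)\le CD(T,Q)$.

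The transitions associated with a given $T$ are disjoint, and each cluster occurs in the corresponding sums \eqref{tele} for only one $T$. Lemmas \ref{comparison} and \ref{exits} now give $\sum|J_Q|\le C$. This proves \eqref{goal} and Theorem \ref{euclid}. \qed

\section{Proof of Lemma \ref{key}}\label{s:key}

By scaling we may assume that $r_Q=1$ and $\sup_{W_Q}|h|=1$. Then $N(Q)\le C$. Constants below do not depend on $\lambda$. Note that $B(x,1)\subset Q$ for $x\in K\cap Q$. We use (T) in two ways.

First, for $x\in K$ and $s\le1$ there is $\Phi=\Phi_{x,s}$, holomorphic off $K\cap\overline B(x,s)$, with $|\Phi|\le1$, $\Phi(\infty)=0$ and $|\Phi'(\infty)|\ge\kappa s$.

Second, fix $t<t'$, and let $H$ be holomorphic with $|H|\le C$ on $Q[t']$. Then
\begin{equation}\label{two}
\sup_{Q[t]}|H|\ge e^{-C\lambda}\quad\Longrightarrow\quad\sup_{K\cap Q}|H|\ge e^{-C'\lambda}.
\end{equation}
Indeed, a bounded chain of disks carries the lower bound to $B(x_0,1/2)$, where $x_0\in K\cap Q$. The set $K\cap\overline B(x_0,1/4)$ has logarithmic capacity at least $\kappa/4$, and the two-constants theorem in $B(x_0,1)$ applies.

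\subsection{Proof of part (a)}
Write $h=\mathcal C(\mu|_Q)+H$, where $H=\mathcal C(\mu|_{\C\setminus Q})$ is holomorphic on $Q[0.9]$. Testing $N(Q)$ with Cauchy kernels gives $|\mathcal C(\mu|_Q)|\le CN(Q)$ outside $Q[0.6]$. By the maximum principle, $|H|\le C$ on $Q[0.9]$.

The set $Q[0.8]\setminus Q[0.6]$ contains a disk of radius $1/20$. By \eqref{freq}, $|h|\ge e^{-C\lambda}$ somewhere in this disk. So either (a) holds, or $|H|\ge e^{-C\lambda}$ at that point. In the second case \eqref{two} gives $x\in K\cap Q$ with $|H(x)|\ge e^{-C\lambda}$.

Let $\Phi=\Phi_{x,s}$ with $s<1/4$. Since $\int\Phi\,d\mu=0$, Cauchy's formula gives
\[
\int_Q\Phi\,d\mu=-\int_{\C\setminus Q}\Phi\,d\mu=\frac1{2i}\oint_{|z-x|=2s}\Phi H\,dz.
\]
Thus $N(Q)\ge cs|H(x)|-Cs^2$. Taking $s$ to be a small multiple of $|H(x)|$ proves (a).

\subsection{Discretization}
We turn to (b). Write $D^*=D^*(Q)$ and $e=e_Q$, and assume that $D^*\le1$. Let $\mathcal F_j$ be the family of maximal clusters in $Q$ of size at most $4^{-j}$, and put
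\[
S_j=\sum_{Q'\in\mathcal F_j}N(Q')\,\delta_{z_{Q'}}+\sigma|_{Q\setminus\bigcup\mathcal F_j}.
\]
By \eqref{tele}, $D_j:=\|S_j\|-N(Q)\le4^{j/4}D^*$.

For an admissible $\uu$, let $\xi=k(f)\,\uu\cdot\mu|_Q$. Let $\xi_j$ be obtained from $\xi$ by moving the mass in each $Q'\in\mathcal F_j$ to $z_{Q'}$. Then $|\xi_j|\le S_j$, and $\xi_j=\xi$ for large $j$. The passage from $\xi_{j+1}$ to $\xi_j$ moves mass by at most $M4^{-j}$. Hence, for Lipschitz $\varphi$,
\begin{equation}\label{lip}
\Big|\int\varphi\,d(\xi-\xi_j)\Big|\le C\,\mathrm{Lip}(\varphi)\,4^{-3j/4}.
\end{equation}
Since $\|\mathcal C(\delta_a-\delta_b)\|_{L^{3/2}(\C)}=C|a-b|^{1/3}$, we also have, for every linear functional $\ell$,
\begin{equation}\label{cauchy}
\|\mathcal C\ell(\xi)\|_{L^{3/2}(Q[1/2])}\le C\sum_{j\ge0}4^{-j/3}\|\ell(\xi_j)\|.
\end{equation}

From now on $\xi$ corresponds to $\uu=\uu_Q$. Write $\xi_j=v_jS_j$ with $|v_j|\le1$. Then
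\begin{equation}\label{positive}
\int\big(1-\re\langle v_j,e\rangle\big)\,dS_j=D_j,
\end{equation}
and the integrand is at least $\frac12|v_j-e|^2$. By the Cauchy--Schwarz inequality, $\|\xi_j-eS_j\|\le C4^{j/4}\sqrt{D^*}$. So the left side of \eqref{cauchy} is at most $C|\ell|$ in general, and at most $C|\ell|\sqrt{D^*}$ if $\ell(e)=0$.

\subsection{End of proof of Lemma \ref{key}}
The idea is that a small $D^*$ makes $(\uu_Q\cdot h)k(f)$ nearly a nonzero constant near some point of $K$. We then show that this contradicts the extremality of $\uu_Q$.

Let $q=\uu_Q\cdot h$, so that $\db(qk(f))=\xi$ on $Q[1/2]$. The holomorphic function $\mathbf H=qk(f)-\mathcal C\xi$ is bounded by $C$ on $\partial Q[0.4]$, hence on $Q[0.4]$. In particular,
\begin{equation}\label{L32}
\|qk(f)\|_{L^{3/2}(Q[0.4])}\le C.
\end{equation}

Choose $l$ so that the oscillation of $f_l$ on $W_Q$ is at least $ce^{-\lambda}$. Polynomials of degree at most $n+2$ in $v$ are linear functionals of $k(v)$. By counting dimensions, there is a polynomial $P$ in one variable, of degree at most $n+1$ and with coefficient norm $1$, such that the functionals
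\[
P(v_l),\ v_1P(v_l),\ \dots,\ v_nP(v_l)
\]
all vanish at $e$. With the convention $f_0=1$, it follows that on $Q[0.4]$
\begin{equation}\label{approx}
qf_mP(f_l)=H_m+E_m,\qquad 0\le m\le n,
\end{equation}
where $H_m$ is holomorphic, $|H_m|\le C$ and $\|E_m\|_{L^{3/2}}\le C\sqrt{D^*}$.

By part (a) and \eqref{flux}, $|q(z_1)|\ge e^{-C\lambda}$ at some $z_1\in Q[0.1]\setminus Q$. So the mean of $\log|q|$ over $B_1=B(z_1,0.1)$ is at least $-C\lambda$. The same holds for $\log|P(f_l)|$. To see this, apply \eqref{harnack} to $\log(|f_l-a|/(1+|a|))$ for each root $a$ of $P$. Thus $|q^{n+2}P(f_l)^{n+3}|\ge e^{-C\lambda}$ at some point of $B_1$.

Consider the bounded holomorphic function
\[
J=H_0^{n+2}P(H_l/H_0).
\]
The $E_m$ are holomorphic on $B(z_1,0.2)$, so on $B_1$ the function $J$ differs from $q^{n+2}P(f_l)^{n+3}$ by at most $C\sqrt{D^*}$. Either (b) holds, or \eqref{two} gives $x\in K\cap Q$ with
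\[
|J(x)|\ge\tau:=e^{-C\lambda}.
\]
We assume the latter, with $\tau\le1/2$. Then $|H_0(x)|$ and $|P(H_l(x)/H_0(x))|$ are at least $c\tau$. The rational map
\[
\mathcal R(y_0,\dots,y_n)=\frac{y_0}{P(y_l/y_0)}\,k\Big(\frac{y_1}{y_0},\dots,\frac{y_n}{y_0}\Big)
\]
is therefore $\tau^{-C}$-Lipschitz within distance $\tau^C$ of $y^*=(H_m(x))_m$. It sends the left sides of \eqref{approx} to $qk(f)$. The vector $a^*=\mathcal R(y^*)$ satisfies $\tau^C\le|a^*|\le\tau^{-C}$.

Let $s=\tau^B$, where $B$ is a large constant, and suppose that $D^*\le s^{24}$. The set where some $|E_m|$ exceeds $s^6$ has area at most $Cs^9$. Off this set, $|qk(f)-a^*|\le\tau^{-C}s$ on $B(x,3s)$. Using \eqref{L32} on the exceptional set, we get
\[
\int_{B(x,3s)}|qk(f)-a^*|\le\tau^{-C}s^3.
\]

Let $0\le\varphi\le1$ equal $1$ on $B(x,2s)$ and be supported in $B(x,3s)$, with $|\nabla\varphi|\le C/s$. Let $\Phi=\Phi_{x,s}$. We have $\int\db\varphi=0$ and $|\int\Phi\,\db\varphi|=\pi|\Phi'(\infty)|$. Integration by parts gives
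\[
\Big|\int\varphi\,d\xi\Big|\le\tau^{-C}s^2,\qquad \Big|\int\varphi\,\Phi\,d\xi\Big|\ge\tau^Cs-\tau^{-C}s^2.
\]
Choose $j$ with $4^{-j/4}$ comparable to $s$, so that $D_j\le Cs^{23}$. The first estimate, together with \eqref{lip} and \eqref{positive}, gives
\[
\int\varphi\,dS_j\le\Big|\int\varphi\,d\xi_j\Big|+D_j\le\tau^{-C}s^2.
\]
But $\Phi\uu_Q$ is also admissible. So the second estimate and \eqref{lip} give
\[
\int\varphi\,dS_j\ge\Big|\int\varphi\,d(\Phi\xi)_j\Big|\ge\tau^Cs-\tau^{-C}s^2.
\]
The exponents $C$ here do not depend on $B$, so these inequalities are incompatible for large $B$. Hence $D^*>s^{24}\ge e^{-C\lambda}$, which proves (b). \qed

\section{Intrinsic Form of the Hypotheses}

We now deduce Theorem \ref{main}. Constants in this section may depend on the domain. In case (a) we use the theorem of Karafyllia and Ntalampekos \cite{KN}: \emph{a Gromov hyperbolic domain in the sphere is conformally equivalent to a uniform circle domain}. In case (b) we use only a M\"obius map.

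In both cases we may then assume that $\Omega=\widehat\C\setminus K$ with $\operatorname{diam}K=1$. By Koebe's theorem, the quasihyperbolic density changes by a bounded factor away from the point sent to $\infty$. Thus $c_\Omega\ge c/d$ on $\{0<d\le1\}$, and in case (b) the short loops persist near $K$. It remains to verify (T) and (S). Points of $Q_0$ with $d$ bounded below lie in $\B(z_{Q_0},L)$ for large $L$, so in (S) only points close to $K$ matter. Let $\tilde d$ be a smooth regularization of $d$, with $|\tilde d/d-1|\le1/100$ and $|\nabla^j\tilde d|\le Cd^{1-j}$ for $j=1,2$.

\begin{lem}[Thickness]
Condition {\rm(T)} holds.
\end{lem}

\begin{proof}
Let $d=d(z)\le1$, and choose $F$ with $|F|\le1$ and $|F'(z)|\ge c/d$. Vitushkin's localization \cite[Ch.~VIII]{G} gives $F_1$, holomorphic off $E=K\cap\overline B(z,td)$, with $|F_1|\le C$ and $F_1(\infty)=0$, such that $F-F_1$ is holomorphic in $B(z,td/2)$. Here $C$ does not depend on $t$. For a large fixed $t$, we get $|F_1'(z)|\ge c/2d$. Since $|F_1'(z)|\le C\gamma(E)/d^2$, we conclude that $\gamma(E)\ge cd$.

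Now let $x\in K$ and $s\le1$. If $K$ covers half of the area of $B(x,s)$, use the inequality $\gamma\ge\sqrt{\mathrm{area}/\pi}$. Otherwise choose finitely many disjoint disks $B(z_i,d_i/2)$, with $z_i\in B(x,s)$ and $d_i=d(z_i)$, such that $\sum d_i^2\ge cs^2$. By the first step there are $\Phi_i$, holomorphic off $K\cap\overline B(z_i,td_i)$, with $\Phi_i'(\infty)=cd_i$ and $|\Phi_i(z)|\le Cd_i/(d_i+|z-z_i|)$. The sum $\sum d_i\Phi_i$ is bounded by $C\int_{B(x,2s)}|z-\zeta|^{-1}dA(\zeta)\le Cs$, and its derivative at infinity is at least $cs^2$. Thus $\gamma(K\cap\overline B(x,(t+1)s))\ge cs$.
\end{proof}

\begin{lem}[Short loops]
In case {\rm(b)}, condition {\rm(S)} holds.
\end{lem}

\begin{proof}
Let $\Gamma$ be a short non-contractible loop through a point $z$ near $K$. Its diameter and the values of $d$ on it are comparable to $d(z)$. Some bounded component $O$ of $\C\setminus\Gamma$ meets $K$. Let $x\in K\cap O$ be nearest to $\Gamma$, and take a size $r$ comparable to $d(z)$ with $r<\min_\Gamma d$. The component of $\{d\le r\}$ containing $x$ lies in $O$, so its hull is a cluster $Q$ for a fixed $M$. The shortest segment from $\Gamma$ to $x$ reaches $\partial Q$ through $\{d\ge r\}$. Hence $z\in\B(z_Q,L)$ for a fixed $L$. So $\mathcal B$ covers $Q_0\cap\Omega$, and we may take $\psi=\tilde d$ and $\eta=0$.
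\end{proof}

\begin{lem}[Uniform circle domains]
In case {\rm(a)}, condition {\rm(S)} holds.
\end{lem}

\begin{proof}
The components of $K$ are points and closed disks. Uniformity is preserved by M\"obius maps and by deleting a point. So any $z,z'\in\Omega\cap\C$ are joined by a curve of length at most $C|z-z'|$, at each point of which $d$ is at least $c$ times the length of the shorter remaining subarc. This has two consequences.

(U1) The quasihyperbolic distance from $z$ to $z'$ is bounded in terms of the ratio $|z-z'|/\min(d(z),d(z'))$.

(U2) Within distance $t$ of any point of $\overline\Omega\cap\C$ there is a point with $d\ge ct$.

Suppose that two disks of $K$, of radii at least $R$, are at distance $b\le R$. Apply (U2) at the closest point of one of them, with $t=\sqrt{bR}$. This gives $ct\le C(b+t^2/R)$, and so $b\ge c_0R$ for a constant $c_0>0$.

Next we claim that for each $\iota>0$ there is $\tau>0$ such that, for $x\in K$ and $r>0$, one of the following holds:
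\begin{itemize}
\item the component of $\{d\le\tau r\}$ containing $x$ has diameter at most $r$;
\item a disk of $K$ of radius at least $r/8$ comes within distance $\iota r$ of $x$.
\end{itemize}
Otherwise take counterexamples with $\tau\to0$, rescale so that $x=0$ and $r=1$, and pass to a Hausdorff limit $K_\infty$ of the rescaled sets. The domain $\C\setminus K_\infty$ is uniform, and $K_\infty$ contains a continuum through $0$ of diameter at least $1/2$. The boundary components of a uniform plane domain are points or quasicircles \cite{MS,GO}, so this continuum lies in a closed Jordan region contained in $K_\infty\cup\{\infty\}$. The interior of that region contains a compact connected subset of $\C$, of diameter at least $1/4$, coming within $\iota$ of $0$. By (U2), this subset eventually lies in the rescaled sets, hence in one of their disks. This contradiction proves the claim.

Let $\omega$ be a smooth cutoff, equal to $1$ on $[0,3/2]$ and to $0$ on $[2,\infty)$, and let $\kappa_0=\min(c_0,1)/10$. For a disk $B=\overline B(a,R)$ of $K$, put $d_B=\dist(\cdot,B)$ and
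\[
\chi_B=\omega\Big(\frac{d_B}{\tilde d}\Big)\,\omega\Big(\frac{d_B}{\kappa_0R}\Big),\qquad
\psi_B=R\log\frac{|z-a|}R,\qquad
\eta_B=z-a-\frac{R^2}{\bar z-\bar a}.
\]
By the separation of the disks, the $\chi_B$ have disjoint supports in $\Omega$. On the support of $\chi_B$, both $\psi_B$ and $|\eta_B|$ are comparable to $d$, while $\Delta\psi_B=0$ and $\partial\eta_B=1$. Set
\[
\psi=\sum\chi_B\psi_B+\Big(1-\sum\chi_B\Big)\tilde d,\qquad \eta=\sum\chi_B\eta_B.
\]
These functions satisfy the bounds in (S).

Given $z$ near $K$, apply the claim at a nearest point $x\in K$, with $r=16d(z)/\kappa_0$ and $\iota=\kappa_0/160$. In the second alternative some $\chi_B$ equals $1$ near $z$, so $\Delta\psi=0$ and $\partial\eta=1$ at $z$. In the first, $x$ lies in a cluster $Q$ of size comparable to $d(z)$, with $M=\max(3,4/\tau)$. Then $z\in\B(z_Q,L)$ for a fixed $L$, by (U1).
\end{proof}

These three lemmas and Theorem \ref{euclid} prove Theorem \ref{main}.

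\begin{proof}[Proof of Corollary \ref{cover}]
There is nothing to prove if all bounded holomorphic functions on $\Omega$ are constant, and the simply connected case is Carleson's theorem. In the remaining case $c_\Omega$ is positive and continuous. The translates of a compact set under the deck group cover $\Omega$. By Koebe's theorem, each deck transformation changes $c_\Omega d$ and quasihyperbolic lengths by a factor of at most $4$. On the compact set, $c_\Omega d$ is bounded below and each point lies on a non-contractible loop of bounded length. So Theorem \ref{main}(b) applies.
\end{proof}

\section{The Ising Energy Metric}\label{s:metric}

We conclude by identifying the metric of \cite[Section 7]{HP}. Let $\Omega$ be bounded with smooth boundary, and let $\mathbf n$ be the outer unit normal. That metric has density $\ell(w)$, defined by the unique holomorphic function on $\Omega\setminus\{w\}$ with
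\[
F(z)=\frac1{z-w}+\ell(w)+O(z-w),\qquad \operatorname{Im}\big(F\,\mathbf n^{1/2}\big)=0\ \text{ on }\partial\Omega.
\]
Let $S$ and $\mathcal L$ be the Szeg\H{o} and Garabedian kernels. The classical identities \cite{Bell} are
\[
\overline{S(z,w)}=\mathbf n(z)\,\mathcal L(z,w)\ \ (z\in\partial\Omega),\qquad
\mathcal L(z,w)=\frac1{2\pi(z-w)}+O(z-w),
\]
together with $2\pi S(w,w)=c_\Omega(w)$. The first shows that $F=2\pi(\mathcal L+S)$ satisfies $\mathbf nF=\bar F$, which is the boundary condition. Hence
\[
\ell=c_\Omega.
\]
The Ising energy metric is therefore the Carath\'eodory metric, and this formula extends it to arbitrary plane domains. On simply connected domains it is the hyperbolic metric, in agreement with \cite{HS}. The hypothesis $\inf c_\Omega d>0$ of Theorem \ref{main} says that the energy density grows at the boundary at the same rate as it does there.

\end{document}
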